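\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\widetilde A}
\newcommand{\tK}{\widetilde K}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Stability threshold of the random Lotka--Volterra system]{The stability threshold of the Lotka--Volterra system with independent Gaussian interactions}
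\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lotka--Volterra system with independent Gaussian interactions of variance $\sigma^2/n$ loses stability exactly at $\sigma=\sqrt2$, as predicted in the physics literature. Below this value, outside an explicit region of unbounded growth, there is a unique saturated equilibrium, it is linearly stable, and the solution converges to it. Above this value every equilibrium is unstable. Earlier proofs of uniqueness and convergence require $\sigma<1/\sqrt2$. Our method partly derandomizes the Jacobian, which makes its spectrum explicit, and then compares the two matrices through resolvents and through determinants.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ matrix with independent $N(0,\sigma^2/n)$ entries, and let $\mu\in\R$. The random Lotka--Volterra system for the abundances of $n$ species is
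\begin{equation}\label{e:LV}
\dot x_i=x_i\Big(1-x_i+(Ax)_i-\frac\mu n\sum_{j=1}^nx_j\Big),\qquad 1\le i\le n.
\end{equation}
An equilibrium $x\ge0$ is \emph{saturated} if the expression in parentheses is at most zero whenever $x_i=0$. Any other equilibrium is linearly unstable and cannot be the limit of a positive solution. We address the following problem.

\begin{question}
For which $\sigma$ does \eqref{e:LV} settle at a stable equilibrium when $n$ is large?
\end{question}

The problem goes back to May \cite{May}, who modelled the Jacobian directly by a random matrix. Non-rigorous mean-field computations of Opper and Diederich \cite{OD} for the related replicator equation, and of Bunin \cite{Bun} and Galla \cite{Gal} for \eqref{e:LV}, predict a transition at $\sigma=\sqrt2$. Using the Kac--Rice formula and the replica method, Ros, Roy, Biroli, Bunin and Turner \cite{Ros} predicted that all equilibria are unstable beyond it.

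On the rigorous side, Bizeul and Najim \cite{BN} studied the regime in which $\sigma$ has order $(\log n)^{-1/2}$ and all species can survive. For $\sigma<1/\sqrt2$ and suitable $\mu$, Clenet, Massol and Najim \cite{CMN} obtained a unique, globally attracting equilibrium from the criterion of Takeuchi and Adachi \cite{TA}. Within that range, Gueddari, Hachem and Najim \cite{GHN} found the distribution of the abundances. These results rest on the symmetric part of $A-I$ being negative definite, which fails for $\sigma>1/\sqrt2$; see the survey \cite{Survey}. We know of no earlier proof of either side of the predicted transition. One obstacle is that the Jacobian contains the diagonal matrix of abundances, which is itself a function of $A$. Spectral studies such as \cite{GGRA} take the two to be independent.

Wang and Wood \cite{WW} met a similar dependence in the non-backtracking spectrum of a random graph, where the diagonal matrix of degrees is determined by the adjacency matrix. They averaged part of their matrix, computed the resulting spectrum exactly, and returned to the original by perturbation theory and by the comparison of log-determinants in \cite{TV}. Our argument has a similar outline, except that we keep the diagonal and average the remaining randomness.

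Write $\beta=\sigma^{-2}$, $\ip vw=\frac1n\sum_i\bar v_iw_i$ and $\|v\|^2=\ip vv$. For $g\in\R^n$, let $\Delta=\Delta(g)$ be the unique number such that
\[
z=\Delta\one+g,\qquad u=z_+\qquad\text{satisfy}\qquad\|u\|^2=\beta .
\]
We call $g$ a \emph{root} of $A$ if $g=Au(g)$. The map $u$ is bounded and continuous, so a root exists by Brouwer's theorem. A saturated equilibrium is a solution of $x=((1-\mu\ip\one x)\one+Ax)_+$. On dividing by $s=\sigma\|x\|$, we see that these equilibria correspond bijectively to the roots with $\Delta+\mu\ip\one u>0$, through
\begin{equation}\label{e:scale}
x=su,\qquad 1/s=\Delta+\mu\ip\one u .
\end{equation}
Let $S$ be the support of $u$, let $k=|S|$, and put $U=\diag(u_i:i\in S)$. For a fixed vector $g$, the conditional mean of $A$ given $Au=g$ is $A_0=\sigma^2g\ip u\cdot$. With a subscript denoting a principal submatrix, we define the rescaled Jacobian and its \emph{partly averaged} version by
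\begin{equation}\label{e:J}
J=U(A_S-I),\qquad J_0=U\big((A_0)_S-I\big).
\end{equation}

The proof has three ingredients. First, the spectrum of $J_0$ is explicit, and the ratio of the characteristic polynomials of $J$ and $J_0$ gives the weight in the Kac--Rice formula for roots. Second, when $\sigma<\sqrt2$, the averaged matrix supplies a Lyapunov function along the trajectory, and a perturbation bound supplies a basin of attraction whose size does not shrink with $n$. Third, stability forces the two log-determinants to agree to leading order, and for $\sigma>\sqrt2$ they do not.

Several of our tools come from elsewhere. Kac--Rice counts of equilibria were carried out for isotropic random fields in \cite{FK,BFK}. Celentano, Fan and Mei \cite{CFM} combined such a count with a finite-time analysis and a local contraction to prove convergence of message passing. We also use Bolthausen's conditioning argument \cite{Bol}, Goh's Lyapunov function \cite{Goh} and the small-gain method of Zames \cite{Zam}.

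\subsection{Results}

We begin with the averaged matrix. For $\Re\lambda\ge0$, let $D=D(\lambda)$ be the diagonal matrix with entries $d_i=u_i/(\lambda+u_i)$ on $S$ and zero elsewhere, and put
\[
\Pi(\lambda)=D-\frac{D\one\,\ip u{D\,\cdot}}{\ip u{D\one}},\qquad W(\lambda)=\det\big(I-A\Pi(\lambda)\big).
\]

\begin{pro}[Spectrum of the averaged Jacobian]\label{p:J0}
Let $g$ be a root of $A$. Then $Ju=J_0u=-\Delta u$. Write $\det(\lambda-J)=(\lambda+\Delta)\chi(\lambda)$ and $\det(\lambda-J_0)=(\lambda+\Delta)\chi_0(\lambda)$. For $\Re\lambda\ge0$,
\begin{equation}\label{e:chi}
\chi_0(\lambda)=\prod_{i\in S}(\lambda+u_i)\cdot\frac{\sigma^2}n\sum_{i\in S}\frac{u_i^2}{\lambda+u_i},\qquad\chi(\lambda)=\chi_0(\lambda)W(\lambda).
\end{equation}
All zeros of $\chi_0$ are real and negative. At the equilibrium \eqref{e:scale}, the eigenvalues of the Jacobian of \eqref{e:LV} are $-1$, the zeros of $\chi$ multiplied by $s$, and the numbers $sz_i$ for $i\notin S$.
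\end{pro}

Let $Z$ be a standard Gaussian variable. Define $\Delta_*$ by $\E(\Delta_*+Z)_+^2=\beta$, and set
\[
\phi_*=\Pr(\Delta_*+Z>0),\qquad p_*=\E(\Delta_*+Z)_+,\qquad\mu_*=-\Delta_*/p_* .
\]
Integration by parts gives $\beta-\phi_*=\Delta_*p_*$. Since $\E Z_+^2=1/2$,
\begin{equation}\label{e:sign}
\Delta_*,\quad\beta-\phi_*\quad\text{and}\quad\sqrt2-\sigma\quad\text{have the same sign.}
\end{equation}

\begin{thm}\label{t:below}
Fix $0<\sigma<\sqrt2$, $\mu\in\R$ and $M\ge1$, and let $x(0)\in[1/M,M]^n$ be deterministic. The following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] If $\mu>\mu_*$, then \eqref{e:LV} has exactly one saturated equilibrium. All eigenvalues of its Jacobian have negative real part, and $x(t)$ converges to it as $t\to\infty$.
\item[(b)] If $\mu<\mu_*$, then there is no saturated equilibrium, and $x(t)$ blows up in finite time.
\end{enumerate}
In case \textup{(a)}, the fraction of surviving species tends to $\phi_*$, and the empirical measure of the equilibrium tends weakly to the law of $(\Delta_*+Z)_+/(\Delta_*+\mu p_*)$, both in probability.
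\end{thm}

Note that the limit $t\to\infty$ is taken with $n$ fixed. Our second theorem shows that the threshold is sharp.

\begin{thm}\label{t:above}
Fix $\sigma>\sqrt2$. There is $c>0$ such that, for large $n$, the following holds with probability at least $1-e^{-cn}$, for all $\mu\in\R$ simultaneously. At every equilibrium $x\ge0$ of \eqref{e:LV}, the Jacobian has an eigenvalue with positive real part. Moreover, the set of $x(0)\in(0,\infty)^n$ for which $x(t)$ converges has Lebesgue measure zero.
\end{thm}

\begin{rem}
For large $\mu$, equilibria exist and solutions are bounded, so Theorem~\ref{t:above} describes persistent fluctuations. Indeed, a union bound gives $\alpha>0$ such that, with probability $1-o(1)$, $\|A\|\le3\sigma$ and all principal submatrices of size at most $\alpha n$ have norm at most $1/4$. Splitting the coordinates of $x\ge0$ at the level $\ip\one x/\alpha$ yields $\ip x{Ax}\le\frac12\|x\|^2+\mu_0\ip\one x^2$ for some $\mu_0=\mu_0(\sigma)$. If $\mu\ge\mu_0$, then $\frac d{dt}\ip\one x\le\ip\one x-\frac12\ip\one x^2$, and every root satisfies $(\Delta+\mu\ip\one u)\ip\one u\ge\beta/2$.
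\end{rem}

\begin{rem}
We use that the entries are Gaussian and independent, and we do not treat correlations between $A_{ij}$ and $A_{ji}$. We also make no claim about convergence from initial conditions that depend on $A$.
\end{rem}

\subsection{Outline}
Section~\ref{s:J0} proves Proposition~\ref{p:J0} and describes the law of $A$ seen from a root. Section~\ref{s:pert} contains the perturbation bounds. Theorem~\ref{t:below} is proved in Section~\ref{s:dyn}, and Theorem~\ref{t:above} in Section~\ref{s:det}. A lemma on logarithmic potentials is left to Appendix~\ref{s:app}.

\subsection{Background definitions}
Vector norms are always normalized as above. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. Scalar functions act on vectors coordinatewise. For a set $N$ of indices, $v_N$ is $v$ with the other coordinates set to zero. We write $\gamma$ and $\gamma_n$ for the standard Gaussian densities on $\R$ and $\R^n$. Positive constants $c,C$ do not depend on $n$ and may change from line to line, and $n$ is assumed large. We use Gaussian concentration for Lipschitz functions freely, including the bound $\Pr(\|A\|>3\sigma)\le e^{-cn}$.

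\section{The spectrum of $J_0$ and the law of a root}\label{s:J0}

\subsection{Spectrum of $J_0$: Proof of Proposition~\ref{p:J0}}
The numbers $d_i$ lie in one closed quadrant, so
\begin{equation}\label{e:quad}
|\ip u{D\one}|\ge\frac1{\sqrt2\,n}\sum_iu_i|d_i|\ge\frac{\|Du\|}{\sqrt{2n}} .
\end{equation}
Thus $\Pi(\lambda)$ is well defined, and it differs from $D$ by a rank-one matrix of norm at most $\sqrt{2n}$. Its range is orthogonal to $u$. Let $P$ be the orthogonal projection onto $u$.

For the rest of this subsection we work in $\mathbb C^S$. There $Au=A_0u=u-\Delta\one$, which gives the eigenvector. We also have
\[
\lambda-J=U(D^{-1}-A_S),\qquad(D^{-1}-A_S)u=(\lambda+\Delta)\one .
\]
Let $B_0$ be the linear map that sends $u$ to $\one$ and equals $D^{-1}$ on $u^\perp$, and let $B=B_0-A_S(I-P)$. Then $\chi=\det U\det B$ and $\chi_0=\det U\det B_0$. The map $DB_0$ is the identity on $u^\perp$, so its determinant is $\sigma^2\ip u{D\one}$. This proves the formula for $\chi_0$.

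If $B_0(v+tu)=w$ with $v\perp u$, then $v=D(w-t\one)$, and orthogonality determines $t$. Hence $(I-P)B_0^{-1}=\Pi(\lambda)$, and $\det B/\det B_0=W(\lambda)$. The sum in \eqref{e:chi} is nonreal for nonreal $\lambda$ and positive for $\lambda\ge0$, which locates the zeros of $\chi_0$.

Finally, the Jacobian of \eqref{e:LV} is block triangular, with diagonal entries $sz_i$ outside $S$ and the block $s(J-\mu u\ip\one\cdot)$ on $S$. This block sends $u$ to $-u$ and agrees with $sJ$ modulo $u$. \qed

\subsection{The matrix seen from a root}
Let $\Q$ be the law under which $g$ is a standard Gaussian vector, $\tA$ is an independent matrix with independent $N(0,\sigma^2/n)$ entries, and
\begin{equation}\label{e:planted}
A=A_0+\tA(I-P).
\end{equation}
Under $\Q$, the vector $g$ is a root of $A$, and $W(\lambda)=\det(I-\tA\Pi(\lambda))$. Concentration of the increasing function $t\mapsto\|(t\one+g)_+\|$ at points on either side of $\Delta_*$, followed by the same argument for the other two quantities, gives for each $\eps>0$
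\begin{equation}\label{e:conc}
\Q\big(|\Delta-\Delta_*|+|k/n-\phi_*|+|\ip\one u-p_*|>\eps\big)\le e^{-c(\eps)n}.
\end{equation}

\begin{lem}\label{l:KR}
For every measurable $F\ge0$,
\[
\E\sum_{g\text{ a root of }A}F(g,A)=\E_\Q\big[\,|W(0)|\,F(g,A)\big].
\]
\end{lem}

\begin{proof}
By monotonicity, $\Delta$ is $1$-Lipschitz for the maximum norm. For almost every $g$ no $z_i$ vanishes, and differentiating $\|u\|^2=\beta$ shows that the derivative of $u$ is $\Pi(0)$.

Splitting $F$, we may assume that it vanishes unless $u_j>0$, for a fixed $j$. Condition on the columns $a_l$ of $A$ with $l\ne j$. Then $g$ is a root exactly when
\[
a_j=\psi(g):=u_j^{-1}\Big(g-\sum_{l\ne j}u_la_l\Big).
\]
The map $\psi$ is locally Lipschitz. Its derivative is $(I-A\Pi(0))/u_j$, where $A$ has $j$th column $\psi(g)$. If $q$ is the density of $a_j$, the area formula shows that the conditional expectation of the sum is
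\[
\int F\,|W(0)|\,u_j^{-n}q(\psi(g))\,dg .
\]
For fixed $u$, the factor $u_j^{-n}q(\psi(g))$ is the conditional density of $Au$ at $g$. The unconditional density of $Au$ is $\gamma_n$, and the law of $A$ given $Au=g$ is \eqref{e:planted}. Integrating over the other columns finishes the proof.
\end{proof}

Distinct minors of $\tA$ are orthogonal, a fact also exploited in \cite{BCG}. Expanding in minors gives, for deterministic $B$,
\begin{equation}\label{e:second}
\E|\det(I-\tA B)|^2=\sum_jj!\,(\sigma^2/n)^j\,e_j(B^*B),
\end{equation}
where $e_j$ is the $j$th elementary symmetric function of the eigenvalues. The matrix $\Pi(0)$ has rank at most $k$. Its largest singular value is at most $1+\|u\|/\ip\one u\le1+\sqrt n$, and the others are at most $1$. Therefore
\begin{equation}\label{e:weight}
\E_\Q\big[W(0)^2\mid g\big]\le\Big(1+\frac{\|u\|}{\ip\one u}\Big)^2\sum_{j=0}^k\prod_{l=k-j+1}^k\frac l{\beta n}\le Cn^2e^{2n\Lambda(k/n)},
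\end{equation}
where $\Lambda(\phi)=0$ for $\phi\le\beta$ and $\Lambda(\phi)=\frac12(\phi\log(\phi/\beta)-\phi+\beta)$ for $\phi\ge\beta$. In particular, $A$ almost surely has finitely many roots.

The next lemma lets us treat the $z_i$ as independent.

\begin{lem}\label{l:prod}
Let $f:\R\to[0,\infty)$ be measurable and bounded by $C_f$ on $[\sqrt\beta,\infty)$. Then
\[
\E_\Q\prod_{i=1}^nf(z_i)\le Cn^3C_f\Big(\sup_t\E f(t+Z)\Big)^{n-1}.
\]
\end{lem}

\begin{proof}
Restrict to the event that $g_j$ is the largest coordinate, so that $\sqrt\beta\le z_j\le\sqrt{\beta n}$. With the other coordinates fixed, change variables from $g_j$ to $\Delta$. The Jacobian is $\sum_iu_i/u_j\le n$. The density $\gamma(g_j)$ is at most $\max\{\gamma(t-\Delta):0\le t\le\sqrt{\beta n}\}$, whose integral over $\Delta$ is at most $1+\sqrt{\beta n}$. Now integrate over the other coordinates with $\Delta$ fixed, and sum over $j$.
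\end{proof}

\subsection{Transferring events below the threshold}

\begin{pro}\label{p:transfer}
Let $\sigma<\sqrt2$, and let $\mathcal G$ be a measurable set of pairs $(g,A)$ with $\Q(\mathcal G)\to1$. With probability $1-o(1)$, every root $g$ of $A$ satisfies $(g,A)\in\mathcal G$.
\end{pro}

\begin{proof}
By Lemma~\ref{l:KR}, it is enough to show that $\E_\Q[|W(0)|;\mathcal G^c]\to0$. Recall that $\phi_*<\beta$ and $\beta>1/2$. Call $g$ \emph{typical} if $k/n\le(\phi_*+\beta)/2$ and $\ip\one u\ge p_*/2$. For typical $g$, the middle expression in \eqref{e:weight} is bounded by a constant. By Cauchy--Schwarz, these $g$ contribute at most $C\Q(\mathcal G^c)^{1/2}$.

The other $g$ have probability at most $e^{-c_0n}$ by \eqref{e:conc}. Choose $\delta>0$ with $\Lambda(\beta+\delta)\le c_0/2$. Then the atypical $g$ with $k/n\le\beta+\delta$ contribute at most $Cne^{-c_0n/2}$.

It remains to treat a given value $\phi=k/n>\beta+\delta$. Put $b=\phi/\beta$. Let $f(t)=1$ for $t\le0$, and $f(t)=be^{-(b-1)t^2/2}$ for $t>0$. Then
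\[
\frac d{dt}\E f(t+Z)=(b-1)\gamma(t)\Big(1-b\int_0^\infty ye^{-by^2/2+ty}\,dy\Big).
\]
The last factor decreases in $t$ and vanishes at $0$, so $\sup_t\E f(t+Z)=(1+\sqrt b)/2$. On the event $|S|=k$, we have $\prod_if(z_i)=\exp(n\Lambda(\phi)+\frac12n\phi\log b)$. Lemma~\ref{l:prod} therefore gives
\[
\Q(|S|=k)\,e^{n\Lambda(\phi)}\le Cn^3\exp\Big(-n\Big[\frac\phi2\log b-\log\frac{1+\sqrt b}2\Big]\Big).
\]
The bracket equals $\frac14(2\phi-1)\log b-\log\cosh(\frac14\log b)$. Since $2\phi-1\ge\log(2\phi)\ge\log b$, it is at least $\frac7{32}\log^2b$, which is bounded away from zero. Summing over $k$ and using \eqref{e:weight} completes the proof.
\end{proof}

\section{Perturbation theory}\label{s:pert}

We first record two properties of $\tA$. The first is the conditioning argument of \cite{Bol}.

\begin{lem}\label{l:adapt}
Let $v_1,\dots,v_m\in\R^n$, with $m<n$, where $v_j$ is a measurable function of $g$ and $\tA v_1,\dots,\tA v_{j-1}$. There are orthonormal vectors $q_1,\dots,q_m$ whose span contains the $v_j$, such that $\tA q_j=\sigma h_j$ and $g,h_1,\dots,h_m$ are independent standard Gaussian vectors. If all $v_j$ are orthogonal to $u$, the $q_j$ can be chosen so too.
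\end{lem}

\begin{proof}
Apply the Gram--Schmidt process, choosing any new direction measurably when $v_j$ lies in the current span. By induction, given $g,h_1,\dots,h_{j-1}$, the vector $q_j$ is fixed, and $\tA$ has its original law on the orthogonal complement of $q_1,\dots,q_{j-1}$.
\end{proof}

\begin{lem}\label{l:res}
Fix $r<1$. Let $B$ be a deterministic complex diagonal matrix with $\|B\|\le2$ and $\frac{\sigma^2}n\tr B^*B\le r^2$. Then $\|(I-\tA B)^{-1}\|\le C$ with probability at least $1-e^{-cn}$, where $c$ and $C$ depend only on $\sigma$ and $r$.
\end{lem}

\begin{proof}
We use the following result.

\begin{thm}[{\cite[Theorem 2.1]{BBvH}}]
Let $X=X_0+\sum_{l\ge1}Z_lX_l$, where the $X_l$ are Hermitian $m\times m$ matrices and the $Z_l$ are independent standard Gaussians. Let $X_{\rm free}=X_0\otimes1+\sum_{l\ge1}X_l\otimes s_l$, where $(s_l)$ is a free semicircular family. Put $a^2=\|\sum_{l\ge1}X_l^2\|$, and let $b^2$ be the norm of the covariance matrix of the entries of $X$. For a universal $C$ and every $t\ge0$, with probability at least $1-e^{-t^2}$, each eigenvalue of $X$ is within $C(\sqrt{ab}\,\log^{3/4}m+bt)$ of the spectrum of $X_{\rm free}$.
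\end{thm}

Take for $X$ the Hermitian dilation of $I-\tA B$. Then $a=O(1)$ and $b=O(n^{-1/2})$. With $t$ a small multiple of $\sqrt n$, it suffices to show that the free version of $I-\tA B$ has a bounded inverse.

Realize $s_{ij}=\ell_{ij}+\ell_{ij}^*$ by creation operators, so that $\ell_{ij}^*\ell_{i'j'}=\delta_{ii'}\delta_{jj'}$. The free version of $\tA$ is $L_++L_-$, where
\[
L_+=\frac\sigma{\sqrt n}\sum_{i,j}E_{ij}\otimes\ell_{ij},\qquad L_-=\frac\sigma{\sqrt n}\sum_{i,j}E_{ij}\otimes\ell^*_{ij},
\]
and the $E_{ij}$ are matrix units. The relations give $\|L_+\|=\sigma$, $\|BL_+\|\le r$, $\|L_-B\|\le r$ and $L_-BL_+=\sigma^2B/n$. Hence
\[
I-(L_++L_-)B=(I-L_-B)(I-L_+B)-\sigma^2B^2/n .
\]
Both factors have bounded inverses, since $(I-L_+B)^{-1}=I+L_+(I-BL_+)^{-1}B$.
\end{proof}

The next lemma plays the part that the Bauer--Fike theorem plays in \cite{WW}. For the dynamics we also need the perturbation to be small on small sets of coordinates.

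\begin{lem}\label{l:K}
Let $\sigma<\sqrt2$. There are $C,\alpha>0$ such that the following holds with $\Q$-probability $1-o(1)$. For all $\Re\lambda\ge0$, the matrix $K(\lambda)=(I-AD(\lambda))^{-1}A$ exists and satisfies
\begin{equation}\label{e:K}
\|K(\lambda)\|\le C,\qquad\|K(\lambda)_N\|\le1/4\quad\text{whenever }|N|\le\alpha n .
\end{equation}
In particular, all eigenvalues of $J$ have negative real part, and $A$ also satisfies \eqref{e:K}.
\end{lem}

\begin{proof}
Condition on $g$. We may assume that $\Delta\ge\Delta_*/2$, that $k/n\le(\phi_*+\beta)/2$, that $\frac1n\sum g_i^4\le4$, and that at least $cn$ of the $u_i$ lie in $[1,2]$.

Along any ray $\arg\lambda=\theta$, the curve $D(\lambda)$ has length at most $\sum_i\int_0^\infty u_i(t^2+u_i^2)^{-1}dt\le\pi n/2$ in operator norm. Also $\|\partial_\theta D\|\le1/2$. So the family $\{D(\lambda)\}$ has an $\eps$-net of size $C(\eps)n$. Since $|d_i|\le1$ and $\sigma^2k/n$ stays below $1$, Lemma~\ref{l:res} applies to $B=\zeta D$ for $|\zeta|\le\zeta_0$, with some $\zeta_0>1$.

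A net argument now gives an event $\mathcal E$, of probability at least $1-e^{-cn}$, on which $\|\tA\|\le3\sigma$ and $\|(I-\zeta\tA D(\lambda))^{-1}\|\le C$ for all such $\zeta$ and $\lambda$. On $\mathcal E$, Cauchy's estimate gives $\|(\tA D)^j\|\le C\zeta_0^{-j}$. The matrix $\tK=(I-\tA D)^{-1}\tA$ is then bounded and Lipschitz in $D$.

Fix $\eps>0$, a value of $\lambda$, and complex unit vectors $a,b$. Choose $m=m(\eps)$ so that, on $\mathcal E$,
\[
\|\tK b-\tA v\|\le\eps/2\qquad\text{for}\qquad v=\sum_{j<m}(D\tA)^jb .
\]
Note that $\|v\|\le C$. Apply Lemma~\ref{l:adapt} to the real and imaginary parts of the summands. It gives $|\ip a{\tA v}|^2\le C\sum_{j\le2m}|\ip a{h_j}|^2$, and each $\ip a{h_j}$ is Gaussian with variance $1/n$. Thus
\[
\Q\big(\mathcal E,\ |\ip a{\tK b}|>\eps\mid g\big)\le e^{-c(\eps)n}.
\]
Take a union bound over the net of $D$'s, over $|N|\le\alpha n$, and over $a,b$ in a $1/4$-net of the unit sphere of the span of $\mathbb C^N$, $u$, $Dg$ and $D^*u$. There are $\exp(O(\alpha\log(1/\alpha))n)$ choices. If $\alpha=\alpha(\eps)$ is small, then with probability $1-o(1)$, for all $\lambda$ and $N$,
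\begin{equation}\label{e:small}
\|\tK_N\|+\|(\tK(Dg-u))_N\|+|\ip u{D\tK(Dg-u)}|\le C\eps .
\end{equation}

By \eqref{e:planted}, $A=\tA+\sigma^2(g-\tA u)\ip u\cdot$. Put
\[
v'=(I-\tA D)^{-1}(g-\tA u)=g+\tK(Dg-u),\qquad\vartheta=1-\sigma^2\ip u{Dv'} .
\]
If $\vartheta\ne0$, the Sherman--Morrison formula shows that $K$ exists and
\[
K=\tK+\sigma^2\vartheta^{-1}v'\,\ip u{(I+D\tK)\,\cdot}.
\]
By \eqref{e:small}, $\vartheta$ is within $C\eps$ of its value for the averaged matrix, namely
\[
1-\sigma^2\ip u{Dg}=(\lambda+\Delta)\frac{\sigma^2}n\sum_{i\in S}\frac{u_i^2}{\lambda+u_i}.
\]
By the first inequality in \eqref{e:quad} and our assumptions on $g$, this has modulus at least $c(|\lambda|+\Delta)/(|\lambda|+2)$. So $|\vartheta|\ge c$ for small $\eps$. Since $\|v'_N\|\le C(\alpha^{1/4}+\eps)$, we obtain \eqref{e:K} by taking $\eps$ and $\alpha$ small.

For the last statement, use $\det(\lambda-J)=\prod_{i\in S}(\lambda+u_i)\det(I-AD)$, and let $\lambda\to\infty$ in \eqref{e:K}.
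\end{proof}

\section{The dynamics: proving Theorem~\ref{t:below}}\label{s:dyn}

In this section $\sigma<\sqrt2$. Until Section~\ref{ss:end} we take $\mu=0$ and work under $\Q$. Put $x^*=u/\Delta$ and $y^*=z/\Delta=\one+Ax^*$. For a positive solution $x$, let $f=x-x^*$ and $w=Af$, so that $\dot x_i=x_i(y_i^*+w_i-x_i)$. Define
\[
V_i(\xi)=\int_{x_i^*}^\xi\Big(1-\frac{x_i^*}t\Big)dt\ge\frac{(\xi-x_i^*)^2}{2\max(\xi,x_i^*)},\qquad V(x)=\frac1n\sum_iV_i(x_i).
\]
Since $\frac d{dt}V_i(x_i)\le f_iw_i-f_i^2$, we have
\begin{equation}\label{e:passive}
2V_i(x_i(t))+\int_0^tf_i^2\le2V_i(x_i(0))+\int_0^tw_i^2 .
\end{equation}

\subsection{A basin of attraction}

\begin{lem}\label{l:basin}
There is $\eps_0>0$ such that, with $\Q$-probability $1-o(1)$, every positive solution with $V(x(0))\le\eps_0$ exists for all time and converges to $x^*$.
\end{lem}

\begin{proof}
Assume \eqref{e:K}. Choose $\kappa>0$ so that, with probability $1-o(1)$, at most $\alpha n/2$ indices have $|y_i^*|\notin[\kappa,1/\kappa]$. Fix $\tau$ in the interval of existence, and write $\|\cdot\|_2$ for the norm of $L^2[0,\tau]$. Put
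\[
E_i=2V_i(x_i(0))+\|w_i\|_2^2,\qquad E=\frac1n\sum_iE_i,\qquad V_0=V(x(0)).
\]

Let $\ell_i$ solve the linearized equation $\dot\ell_i=x_i^*(w_i-\ell_i)$ with $\ell_i(0)=0$, and let $r=f-\ell$. By \eqref{e:passive} and $\|\ell_i\|_2\le\|w_i\|_2$,
\begin{equation}\label{e:crude}
\|r_i\|_2\le2\sqrt{E_i}\qquad\text{for all }i.
\end{equation}
Since $w=A(\ell+r)$, the signal $w$ is the output of a stable causal linear system with input $r$ and transfer function $K(\Delta\lambda)$. Plancherel's theorem and \eqref{e:K} give, for $|N|\le\alpha n$,
\begin{equation}\label{e:gain}
\|w\|_2\le C\|r\|_2,\qquad\|w_N\|_2\le\tfrac14\|r_N\|_2+C\|r_{N^c}\|_2 .
\end{equation}

Let $\theta\in(0,1)$ be small. By \eqref{e:passive}, there is $\nu=\nu(\theta,\kappa)>0$ such that $E_i\le\nu$ and $|y_i^*|\in[\kappa,1/\kappa]$ imply $|f_i|\le\theta\kappa$ on $[0,\tau]$. Let $N$ be the set of indices failing one of these two conditions. For either sign of $y_i^*$,
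\[
\dot r_i=-|y_i^*|r_i+f_i(w_i-f_i),\qquad r_i(0)=f_i(0).
\]
Hence, for $i\notin N$,
\[
\|r_i\|_2\le\frac{|f_i(0)|}{\sqrt{2|y_i^*|}}+\theta\|w_i-f_i\|_2\le\sqrt{2V_i(x_i(0))}+2\theta\sqrt{E_i}.
\]

Suppose that $E\le\alpha\nu/2$, so that $|N|\le\alpha n$. We have just shown that $\|r_{N^c}\|_2\le\sqrt{2V_0}+2\theta\sqrt E$. By \eqref{e:crude} and \eqref{e:gain},
\[
\|r_N\|_2\le2\sqrt{2V_0}+\tfrac12\|r_N\|_2+2C\|r_{N^c}\|_2 .
\]
It follows that $\sqrt E\le C_1(\sqrt{V_0}+\theta\sqrt E)$, with $C_1\ge1$ independent of $\theta$. Taking $\theta=1/(2C_1)$ gives $E\le4C_1^2V_0$.

Choose $\eps_0$ with $4C_1^2\eps_0<\alpha\nu/2$. Since $E$ is continuous in $\tau$, the bound holds for all $\tau$. By \eqref{e:passive}, the solution is bounded, hence global, and $f$ is square integrable. As $\dot f$ is bounded, $f(t)\to0$.
\end{proof}

\subsection{Reaching the basin}

\begin{lem}\label{l:reach}
Let $x(0)\in[1/M,M]^n$ be deterministic. For each fixed large $T$, with $\Q$-probability $1-o(1)$, the solution exists on $[0,T]$ and $V(x(t_0))\le CT^{-1/6}$ for some $t_0\le T$. The constant $C$ depends only on $\sigma$ and $M$.
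\end{lem}

\begin{proof}
After $T$ we choose, in this order, a large $L$, a small $\eta$ and a small step $h$. Constants do not depend on these parameters. We assume that $A$ satisfies \eqref{e:K}. Define an approximate solution by $\tx(0)=x(0)$ and
\[
\dot{\tx}_i=\tx_i(\ty_i-\tx_i),\qquad\ty=\one+A\xi,\qquad\xi(t)=\tx(h\lfloor t/h\rfloor).
\]
Let $\mathcal V$ be the span of $u$ and the finitely many values of $\xi$ on $[0,T]$. Apply Lemma~\ref{l:adapt} to the images of these values under $I-P$, and add $q_0=\sigma u$ and $h_0=g$. Each $v\in\mathcal V$ is then of the form $\sum a_jq_j$, and
\[
Av=\sigma\sum_{j\ge0}a_jh_j,\qquad(A-A_0)v=\sigma\sum_{j\ge1}a_jh_j .
\]
Put $F(t)=\E(1+\sqrt tZ)_+^2$. The uniform law of large numbers shows that, with probability $1-o(1)$, all nonzero $v\in\mathcal V$ satisfy
\begin{gather}
\|(\one+Av)_+\|^2\le F(\sigma^2\|v\|^2)+\eta(1+\|v\|^2),\qquad|\ip u{(A-A_0)v}|\le\eta\|v\|,\label{e:T1}\\
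\frac1n\sum_i\exp\Big(\frac{(Av)_i^2}{4\sigma^2\|v\|^2}\Big)\le2.\label{e:T2}
\end{gather}

\medskip\noindent\textbf{Step 1: A Lyapunov function.}
Let $\rho=\sigma^2\phi_*<1$, $m_*=\beta/\Delta_*^2$, $m=\|x^*\|^2$ and $p=\ip\one{x^*}$. By \eqref{e:conc}, we may assume that $|m-m_*|\le\eta$ and $c\le p\le C$. Since $F'(t)=\Pr(1+\sqrt tZ>0)$, the function $F$ is concave. Its tangent at $\Delta_*^{-2}$ gives
\begin{equation}\label{e:tangent}
F(\sigma^2b^2)\le m_*+\rho(b^2-m_*)\qquad(b\ge0).
\end{equation}

Let $B>M$ be a constant, and consider the initial interval of $[0,T]$ on which $\|\tx\|\le B$. There \eqref{e:T2} bounds the fifth empirical moment of $\ty$ by $C(B)$. The inequality $\frac d{dt}\tx_i^4\le\frac45((\ty_i)_+^5-\tx_i^5)$ then bounds the fourth moment of $\tx$. Thus $\|\dot{\tx}\|\le C(B)$, and $\|\tx-\xi\|\le\eta$ once $h$ is small.

From \eqref{e:T1} and \eqref{e:tangent},
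\[
\frac d{dt}\ip\one\tx\le\frac12\|\ty_+\|^2-\frac12\|\tx\|^2\le\frac{1-\rho}2\big(m-\|\tx\|^2\big)+C(B)\eta .
\]
Next, $\ip{x^*}{A_0v}=(1-p/m)\ip{x^*}v$, because $\ip{x^*}{Ax^*}=m-p$. By \eqref{e:T1} we may replace $A$ by $A_0$ in the derivative of $\ip{x^*}{\log\tx}$, which gives
\[
\frac d{dt}\ip{x^*}{\log\tx}\ge\frac pm\big(m-\ip{x^*}\tx\big)-C(B)\eta .
\]
Combining the two estimates,
\begin{equation}\label{e:lyap}
\frac d{dt}\Big[\ip\one\tx-\frac{(1-\rho)m}p\ip{x^*}{\log\tx}\Big]\le-\frac{1-\rho}2\|\tx-x^*\|^2+C(B)\eta .
\end{equation}
Since $\log t\le2\sqrt t$, the bracket is at least $\frac12\ip\one\tx-C$. If $C(B)\eta T\le1$, we conclude that
\begin{equation}\label{e:energy}
\ip\one{\tx(t)}+\int_0^t\|\tx-x^*\|^2\le C,
\end{equation}
with $C$ independent of $B$.

Let $b$ be the maximum of $\|\tx\|$ on the interval. By \eqref{e:T2}, \eqref{e:energy} and Cauchy--Schwarz,
\[
\frac d{dt}\|\tx\|^2\le\frac2{3n}\sum_i\big((\ty_i)_+^3-\tx_i^3\big)\le C(1+b^3)-c\|\tx\|^4 .
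\]
Evaluating this at the maximum gives $b\le C$, again independently of $B$. Fix $B$ larger than this constant. Then the interval is all of $[0,T]$.

\medskip\noindent\textbf{Step 2: Comparison with the true solution.}
Let $\delta=\log x-\log\tx$. Take any $\tau\le T$ such that $x$ exists and $\|\delta\|^2\le\alpha/2$ on $[0,\tau]$. For $\omega\ge1$, put $\|v\|_\omega^2=\int_0^\tau e^{-2\omega t}\|v(t)\|^2dt$. With $L\ge M$, let $a=(x-L)_+$ and $\tilde a=(\tx-L)_+$.

The function $\Theta(t)=\int_0^t(t'-L)_+\,dt'/t'$ is nonnegative and vanishes at each $x_i(0)$. Also $\frac d{dt}\Theta(x_i)=a_i(y_i-L)-a_i^2$, where $y=\one+Ax$. Multiplying by $e^{-2\omega t}$ and integrating by parts, for both $x$ and $\tx$, gives
\[
\|a\|_\omega^2\le\int_0^\tau e^{-2\omega t}\ip a{y-L\one}\,dt,\qquad\|\tilde a\|_\omega\le\|(\ty-L)_+\|_\omega\le Ce^{-cL^2}.
\]
The last inequality uses \eqref{e:T2}. If $a_i>0$, then $\tx_i>L/e$ or $\delta_i>1$. For large $L$, the support of $a$ therefore has size at most $\alpha n$, and $\ip a{Aa}\le\frac14\|a\|^2$. Now write
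\[
y=\ty+A(\tx-\xi)+A(x\wedge L-\tx\wedge L)-A\tilde a+Aa,
\]
and note that $|x_i\wedge L-\tx_i\wedge L|\le L|\delta_i|$. With $\eta'=\eta+e^{-cL^2}$, we obtain
\[
\|a\|_\omega+\|x-\tx\|_\omega\le C(L\|\delta\|_\omega+\eta').
\]

Since $\dot\delta=(A-I)(x-\tx)+A(\tx-\xi)$, it follows that $\|\dot\delta\|_\omega\le C_2(L\|\delta\|_\omega+\eta')$. Young's inequality gives $\|\delta\|_\omega\le\|\dot\delta\|_\omega/\omega$. Taking $\omega=2C_2L$, we find
\[
\sup_{t\le\tau}\|\delta\|^2+\int_0^\tau\|x-\tx\|^2\le Ce^{4C_2LT}\big(\eta+e^{-cL^2}\big)^2 .
\]
The right side is as small as we wish when $L$ is large and then $\eta$ is small. By continuity, $x$ exists on $[0,T]$, and we may assume that $\int_0^T\|x-\xi\|^2\le1/T$.

\medskip\noindent\textbf{Step 3: The value of $V$.}
By \eqref{e:energy} and Step 2, there is $t_0\le T$ with $\|f(t_0)\|^2\le C/T$. Let $N=\{i:x_i(t_0)<x_i^*/2\}$. With probability $1-o(1)$, at most $CT^{-1/3}n$ indices have $0<x_i^*<T^{-1/3}$. By Chebyshev's inequality for the others, $|N|\le CT^{-1/3}n$.

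Outside $N$ we have $V_i(x_i(t_0))\le|f_i(t_0)|$, so these indices contribute at most $CT^{-1/2}$ to $V$. On $N$ we use \eqref{e:passive}, with $V_i(x_i(0))\le C(1+(x_i^*)^2)$ and $w=A(\xi-x^*)+A(x-\xi)$. By \eqref{e:T2} and Cauchy--Schwarz, $\|(Av)_N\|^2\le CT^{-1/6}\|v\|^2$ for $v\in\mathcal V$. Apply this to $v=x^*$, recalling that $x^*=(\one+Ax^*)_+$, and to $v=\xi-x^*$. The indices in $N$ then contribute at most
\[
CT^{-1/6}\Big(1+\int_0^T\|\xi-x^*\|^2\Big)+C/T\le CT^{-1/6}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:below}}\label{ss:end}
Let $x^0$ be the solution of \eqref{e:LV} with $\mu=0$ and the given initial condition. Combine \eqref{e:conc} and Lemmas~\ref{l:K}, \ref{l:basin} and~\ref{l:reach} with Proposition~\ref{p:transfer}. With probability $1-o(1)$, \emph{every} root of $A$ has the following properties:
\begin{itemize}
\item $\Delta$, $k/n$, $\ip\one u$ and the empirical measure of $u$ are within $o(1)$ of their limits under $\Q$;
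\item no $z_i$ vanishes, and all eigenvalues of $J$ have negative real part;
\item $x^0(t)\to u/\Delta$ as $t\to\infty$.
\end{itemize}
A trajectory has only one limit, so the root is unique. The statements about equilibria now follow from \eqref{e:scale} and Proposition~\ref{p:J0}.

For general $\mu$, let $b$ solve
\[
b'(\tau)=1-\big(1+\mu\ip\one{x^0(\tau)}\big)b(\tau),\qquad b(0)=1 .
\]
Then $b>0$, and differentiation shows that $x(t)=b(\tau)x^0(\tau)$, with $t=\int_0^\tau1/b$, solves \eqref{e:LV}. If $\mu>\mu_*$, then $b\to\Delta/(\Delta+\mu\ip\one u)$, so $t\to\infty$ and $x(t)$ tends to the point \eqref{e:scale}. If $\mu<\mu_*$, then $b$ grows exponentially and $\int_0^\infty1/b<\infty$, so $x$ blows up in finite time. \qed

\section{Comparing determinants: proving Theorem~\ref{t:above}}\label{s:det}

Let $\mathcal S$ be the event that $\|A\|\le3\sigma$ and $\chi$ has no zero with positive real part. By Lemma~\ref{l:KR}, our main task is to prove that
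\begin{equation}\label{e:goal}
\E_\Q\big[\,|W(0)|;\mathcal S\big]\le e^{-cn}.
\end{equation}
We will show that $W(\lambda)$ cannot be exponentially large on $\mathcal S$, and that it usually is for small $\lambda>0$. The first fact rests on a deterministic lemma, proved in Appendix~\ref{s:app}.

\begin{lem}\label{l:pot}
Given $R,\eps,\lambda>0$, there are $\eta>0$ and a finite set $\mathcal F\subset\{\Re\zeta>2\}$ with the following property. Let $\nu$ and $\nu_0$ be measures on $\{\Re w\le0\}$ of equal mass at most $1$, with second moments at most $R$. Put $H(\zeta)=\int\log|\zeta-w|\,d(\nu-\nu_0)(w)$. If $|\int w\,d(\nu-\nu_0)|\le\eta$ and $H\le\eta$ on $\mathcal F$, then $H(\lambda)\le\eps$.
\end{lem}

\begin{lem}\label{l:upper}
For fixed $\eps,\lambda>0$, we have $\Q(\mathcal S,\ |W(\lambda)|>e^{\eps n})\le e^{-cn^2}$.
\end{lem}

\begin{proof}
Condition on $g$. Let $\nu$ and $\nu_0$ give mass $1/n$ to each zero of $\chi$ and $\chi_0$, respectively. Then $H=\frac1n\log|W|$. On $\mathcal S$, both measures live in the closed left half-plane. Their second moments are at most $\beta(1+3\sigma)^2$, as one sees by bounding $\|J\|_F$ and $\|J_0\|_F$. Take $\eta$ and $\mathcal F$ from Lemma~\ref{l:pot}.

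The difference of the first moments is $\frac1n\tr(J-J_0)$, a centered Gaussian of variance at most $n^{-2}$. Its modulus exceeds $\eta$ with probability at most $e^{-cn^2}$.

Now fix $\zeta\in\mathcal F$, and put $D=D(\zeta)$ and $B=I-\tA D$. Since $|d_i|\le u_i/2$, we have $\frac{\sigma^2}n\tr D^*D\le1/4$. By \eqref{e:second}, $\E|\det B|^2\le4/3$. Together with Lemma~\ref{l:res}, this shows that for $\tau>0$ the variable
\[
\Psi=\tfrac12\log\det(B^*B+\tau^2I)
\]
has median at most $\log4+Cn\tau^2$. Fix $\tau$ with $C\tau^2\le\eta/4$. As a function of the standardized entries of $\tA$, the variable $\Psi$ is $\sigma/(2\tau)$-Lipschitz for the Frobenius norm. Hence, outside an event of probability $e^{-cn^2}$, we have $\Psi\le\eta n/2$ and $\|\tA\|\le n$.

The matrix $I-\tA\Pi(\zeta)$ then differs from $B$ by a rank-one matrix of norm at most $\sqrt2\,n^{3/2}$. Therefore
\[
|W(\zeta)|\le(1+\sqrt2\,n^{3/2}/\tau)\,e^\Psi\le e^{\eta n}.
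\]
A union bound over $\mathcal F$ and Lemma~\ref{l:pot} finish the proof.
\end{proof}

\begin{lem}\label{l:lower}
Fix $c_1>0$. Let $B$ be a deterministic real matrix with $\Pr(\sigma\|Bh\|<1)\le e^{-8c_1n}$, where $h$ is a standard Gaussian vector. Then $\Pr(|\det(I-\tA B)|\le e^{c_1n})\le e^{-c_1n}$ for all $n\ge n_0(\sigma,c_1)$.
\end{lem}

\begin{proof}
Put $T=I-\tA B$, $r(v)=\sigma^2\|Bv\|^2$, $L=e^{2c_1n}$ and $R=2\sigma^2nL^2$. Consider
\[
X=\int_{r(v)\le R}\gamma_n(Tv)\,dv=\frac{\Pr_h\big(r(T^{-1}h)\le R\big)}{|\det T|}.
\]
For fixed $v$, we have $\E\gamma_n(Tv)=(1+r)^{-n/2}\gamma_n(v/\sqrt{1+r})$, with $r=r(v)$. The map $v\mapsto v/\sqrt{1+r(v)}$ is a bijection from $\R^n$ onto $\{r<1\}$, with Jacobian $(1+r)^{-n/2-1}$. Thus $\E X\le(1+R)e^{-8c_1n}$.

The determinant of $T$ is affine in each $\tA_{ij}$, and its logarithmic derivative in that variable is $-(BT^{-1})_{ji}$. So this entry is either zero or of the form $1/(b-\tA_{ij})$, with $b$ independent of $\tA_{ij}$. Hence all entries of $BT^{-1}$ have modulus at most $L$, except with probability $Cn^{5/2}/L$. When they do, Markov's inequality gives $X\ge1/(2|\det T|)$. The probability in the lemma is therefore at most $2e^{c_1n}\E X+Cn^{5/2}/L\le e^{-c_1n}$.
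\end{proof}

\subsection{Proof of Theorem~\ref{t:above}}
On $\mathcal S$ we have $|W(0)|\le e^{C_0n}$ for some $C_0=C_0(\sigma)$, since $\Pi(0)$ has at most one singular value above $1$. We first discard two sets of vectors $g$.

By \eqref{e:sign}, $\phi_*>\beta$. By \eqref{e:conc} and \eqref{e:weight}, there is $\delta>0$ such that the event $k\le(\beta+3\delta)n$ contributes at most $e^{-cn}$ to \eqref{e:goal}. Next, Lemma~\ref{l:prod} with $f=1+\kappa^{-1}1_{(0,\kappa)}$ gives
\[
\Q\big(\#\{i:0<u_i<\kappa\}\ge\delta n\big)\le C(\kappa)n^32^n\kappa^{\delta n}.
\]
Fix $\kappa>0$ so small that this is at most $e^{-(C_0+1)n}$. It remains to treat the event $\mathcal T$ that at least $(\beta+2\delta)n$ indices have $u_i\ge\kappa$.

Let $\lambda>0$ satisfy $(\kappa/(\kappa+\lambda))^2\ge\beta/(\beta+\delta)$. On $\mathcal T$, the real matrix $\Pi(\lambda)$ has at least $(\beta+2\delta)n-1$ singular values that are at least $\kappa/(\kappa+\lambda)$. So $\Pr_h(\sigma\|\Pi(\lambda)h\|<1)$ is at most the probability that a chi-square variable with that many degrees of freedom is below $(\beta+\delta)n$. Lemma~\ref{l:lower} now gives $c_1=c_1(\sigma,\delta)>0$, independent of $\lambda$, such that
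\begin{equation}\label{e:rare}
\Q\big(|W(\lambda)|\le e^{c_1n}\mid g\big)\le e^{-c_1n}\qquad\text{on }\mathcal T.
\end{equation}

Choose $\eps\in(0,1)$ with $(C_0+3)\eps\le c_1$. Put $Y=\prod_{i\in S}(1+\lambda/u_i)$. We have
\[
\sup_t\E\Big[\big(1+\lambda/(t+Z)\big)^{1-\eps}-1;\ t+Z>0\Big]\le\lambda^{1-\eps}(1+1/\eps).
\]
By Lemma~\ref{l:prod}, we can therefore fix $\lambda$ so small that $\E_\Q Y^{1-\eps}\le e^{\eps n}$.

On $\mathcal S$, the zeros of $\chi$ lie in the closed left half-plane, so $|\chi(0)|\le|\chi(\lambda)|$. The explicit formula \eqref{e:chi} gives $\chi_0(\lambda)\le Y\chi_0(0)$. Hence $|W(0)|\le Y|W(\lambda)|$. By Lemma~\ref{l:upper}, we may restrict to $|W(\lambda)|\le e^{\eps n}$, at a cost of $e^{C_0n-cn^2}$. Then
\[
|W(0)|\le e^{C_0\eps n}\big(e^{\eps n}Y\big)^{1-\eps}.
\]
Since $Y$ depends only on $g$, \eqref{e:rare} bounds the remaining contribution by
\[
e^{(C_0+1)\eps n}\,e^{-c_1n}\,\E_\Q Y^{1-\eps}\le e^{-\eps n}.
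\]
This proves \eqref{e:goal}.

With probability at least $1-e^{-cn}$, then, $\chi$ has a zero with positive real part at every root. By Proposition~\ref{p:J0}, every saturated equilibrium is linearly unstable, whatever the value of $\mu$. At any other equilibrium, the positive growth rate of an absent species is an eigenvalue of the Jacobian.

Finally, a convergent positive solution tends to one of the finitely many saturated equilibria. By the center-stable manifold theorem \cite[Theorem III.7]{Shub}, it eventually lies on a local $C^1$ manifold of positive codimension through that equilibrium. Its initial condition thus belongs to a countable union of preimages of null sets under the flow, which is a null set. \qed

\appendix
\section{Proof of Lemma~\ref{l:pot}}\label{s:app}

Suppose that the lemma fails. Then there is a sequence of counterexamples in which $\eta\to0$ and the sets $\mathcal F$ increase to a dense subset of $\{\Re\zeta>2\}$. The second moments are bounded, so along a subsequence the measures converge weakly. Their first moments converge too, as do their logarithmic potentials at each point of $\{\Re\zeta>0\}$.

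The limits $\nu$ and $\nu_0$ have the same mass and the same first moment. The corresponding function $H$ is harmonic on $\{\Re\zeta>0\}$. It satisfies $H\le0$ on $\{\Re\zeta>2\}$ and $H(\lambda)\ge\eps$.

For $\Re w\le0$ and $t>0$, Taylor's formula gives
\[
\big|\log|1-w/t|+\Re w/t\big|\le\frac{|w|^2}{2t^2}.
\]
Hence $|H(t)|\le R/t^2$. On the other hand, Harnack's inequality for the nonnegative harmonic function $-H$ on $\{\Re\zeta>2\}$ gives $-H(t)\ge-H(3)/(t-2)$ for $t\ge3$. Letting $t\to\infty$ shows that $H(3)=0$. By the maximum principle, $H$ vanishes on $\{\Re\zeta>2\}$, and by analyticity it vanishes on $\{\Re\zeta>0\}$. This contradicts $H(\lambda)\ge\eps$. \qed

\end{document}
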